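# Mixtures of linear regressions can be learned in polynomial time

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that every mixture of $k$ linear regressions with standard Gaussian covariates in $\mathbb R^d$ can be learned to total variation error $\varepsilon$ with $\mathrm{poly}(d,k,1/\varepsilon)$ samples and arithmetic operations. The weights and regressors are arbitrary, and the noise levels may be unknown, unequal or zero. Noiseless regressors of non-negligible weight are recovered exactly, with no dependence on their separation. For noisy parameter estimation we find the threshold. Any constant ratio of separation to noise gives polynomial time, while any vanishing ratio requires superpolynomially many samples. The method extends the response slicing of Lanteri, Maggioni and Vigogna from one index to a mixture of indices.

## 1. Introduction

For $w\in\mathbb R^d$ and $\sigma\ge0$, let $P_{w,\sigma}$ be the law of $(X,Y)$, where
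$$X\sim N(0,I_d),\qquad Y=\langle w,X\rangle+\sigma\xi,$$
and $\xi\sim N(0,1)$ is independent of $X$. A *mixture of $k$ linear regressions* ($k$-MLR) is a law
$$P=\sum_{i=1}^k p_iP_{w_i,\sigma_i}.$$
The learner knows $k\ge2$ and receives independent samples from $P$, without component labels.

We work in the real-number model. Arithmetic, comparisons, elementary functions and drawing a sample have unit cost. Symmetric eigendecomposition has polynomial cost. Time bounds therefore include sample bounds. All implied constants are absolute.

### 1.1 Previous results

Tensor methods apply when the regressors are linearly independent and well conditioned [15]. Without that assumption, the known bounds are as follows.

* Li and Liang [10] recover separated noiseless regressors in time exponential in $k$.
* Chen, Li and Song [2] improve the dependence to $\exp(\tilde O(\sqrt k))$ and leave polynomial time open.
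* Diakonikolas and Kane [4] give quasi-polynomial algorithms for density estimation, parameter estimation and mixtures of hyperplanes. For density estimation the dependence on $k$ and $\varepsilon$ is $(k/\varepsilon)^{O(\log^2k)}$.
* Diakonikolas and Kane [5] estimate the density in time $\mathrm{poly}(d,k)\,(1/\varepsilon)^{O(1/\sigma^2)}$ when $|w_i|\le1$ and all noise levels equal $\sigma\in(0,1]$. This is polynomial only for $\sigma$ bounded below. They ask whether the dependence on $\sigma$ can be removed.
* For noisy parameter estimation, [4] needs the separation to exceed the noise by a factor polynomial in $k$. The local analysis of EM by Kwon and Caramanis [8] needs a factor $\tilde\Omega(k)$. Huang and Chen [7] improve the noise tolerance, in quasi-polynomial time.

Several neighbouring problems were solved in 2026: positive ReLU networks [3, 16], Gaussian location mixtures [6], and regression with self-selection [17]. These are different models. To my knowledge the bounds above remain the best for $k$-MLRs.

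### 1.2 New results

**Theorem 1 (density estimation).** There is an algorithm with running time $\mathrm{poly}(d,k,1/\varepsilon)$ that, for every $k$-MLR $P$, returns with probability at least $0.9$ a law $\hat P$ with $d_{TV}(P,\hat P)\le\varepsilon$. One can sample from $\hat P$ in expected polynomial time.

This answers the question of [5]. The cost does not depend on the noise levels or on the norms of the regressors, even logarithmically.

Fix $\alpha\in(0,1/4]$ and call component $i$ *heavy* if $p_i\ge\alpha$.

**Theorem 2 (list recovery and exact recovery).** Let $\gamma\in(0,1/2]$. In time $\mathrm{poly}(d,1/\alpha)\,k^{O(\log(1/\gamma))}$ one can compute a list of at most $k^{O(\log(1/\gamma))}\log(d/\alpha)$ pairs $(u,h)$. With probability at least $0.98$, every heavy component $i$ has a pair with
$$|u-w_i|\le\gamma\sigma_i,\qquad \sigma_i\le h\le20\sigma_i .$$
In particular, if all components are heavy and noiseless, the set $\{w_1,\dots,w_k\}$ can be found exactly in time $\mathrm{poly}(d,k,1/\alpha)$, with probability at least $0.9$.

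**Theorem 3 (noisy parameter estimation).** Suppose that $p_i\ge\alpha$, $\sigma_i\le\sigma$ and $|w_i-w_j|\ge\Delta>0$ for all $i\ne j$, where only the bounds $\alpha,\sigma,\Delta$ are known. Put $\lambda=1+\sigma/\Delta$ and let $\varepsilon\in(0,1)$. In time
$$\mathrm{poly}(d)\,\big(\lambda/(\alpha\varepsilon)\big)^{O(\lambda)}$$
one can compute estimates that, with probability at least $0.9$ and up to relabelling, satisfy
$$|\hat w_i-w_i|\le\varepsilon\Delta,\qquad |\hat\sigma_i^2-\sigma_i^2|\le\varepsilon\Delta^2,\qquad|\hat p_i-p_i|\le\varepsilon .$$

**Theorem 4 (lower bound).** Let $\Lambda=\sigma/\Delta$ satisfy $100\le\Lambda\le\exp(\frac12\sqrt{\log k})$, and let $d\ge\log k$. Consider $k$-MLRs with weights at least $1/(2k)$, separation $\Delta$ and known common noise level $\sigma$. Any estimator that finds all regressors with error below $\Delta/2$, with probability $2/3$, needs at least $\frac13k^{\Lambda/(600\log\Lambda)}$ samples.

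So, for inverse-polynomial weights and accuracy, parameter estimation takes polynomial time when $\sigma/\Delta$ is bounded. It needs superpolynomially many samples when $\sigma/\Delta\to\infty$, since decreasing $\Delta$ only makes the problem harder. The exponent in Theorem 3 is optimal up to a factor $\log\lambda$.

**Theorem 5 (hyperplanes).** Given samples from $\sum_{i\le k}p_iN(0,I-v_iv_i^\top)$ with $|v_i|=1$, one can compute at most $k$ unit vectors in time $\mathrm{poly}(d,k,1/\alpha,\log(1/\varepsilon))$. With probability at least $0.9$, every heavy $v_i$ is within $\varepsilon$ of one of them, up to sign.

The exponents are large and have not been optimized. The law $\hat P$ in Theorem 1 need not be a $k$-MLR.

### 1.3 Method and credit

Lanteri, Maggioni and Vigogna [9] estimate a single index by conditioning $X$ on a slice of the response. The conditional law is thin along the index, and dyadically finer slices sharpen the estimate down to the noise level.

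We slice the residual $Y-\langle u,X\rangle$ at a current guess $u$. Each component then becomes thin along its own error $w_i-u$. Finding these directions to constant accuracy lets us improve the guess and halve the slice.

To find the directions we use the implicit moment computation of Liu and Li [11] and Diakonikolas and Kane [5], followed by random contractions as in Barak, Kelner and Steurer [1]. That combination, inside a loop that localizes, refines and prunes, was used for ReLU networks in [3, 16]. We prove the versions we need.

Three further steps are specific to this paper.

1. A sample-certified jump skips all irrelevant scales (Lemma 7).
2. A density fit handles unknown, unequal and zero variances (Section 4).
3. Traces of the slice moments locate regressors below the noise level, without knowledge of the $\sigma_i$ (Section 5).

Every subroutine call uses fresh samples. An algorithm aborts if a list exceeds its stated size. We write $|\cdot|$ for the Euclidean norm of a vector or tensor, $\|\cdot\|$ for the operator norm, and $\iota=\sqrt{-1}$.

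## 2. Slices and their thin directions

For $u\in\mathbb R^d$ put
$$r_u=Y-\langle u,X\rangle,\qquad s_i(u)=\sqrt{|w_i-u|^2+\sigma_i^2}.$$
Under component $i$ we have $r_u\sim N(0,s_i(u)^2)$. Each $s_i$ is $1$-Lipschitz.

A *thin mixture* is a random pair $(W,X)$, with $0\le W\le1$, such that for all $f\ge0$
$$\mathbb E[Wf(X)]=\sum_{i=1}^kq_i\,\mathbb E_{G\sim N(0,I-\theta_i\theta_i^\top)}f(G),$$
where $q_i\ge0$ and $|\theta_i|\le1$. Necessarily $\sum_i q_i\le1$.

**Lemma 1 (the slice $(u,h)$).** Let $h>0$ and $W=\exp(-r_u^2/2h^2)$. Then $(W,X)$ is a thin mixture with
$$q_i=\frac{p_ih}{\sqrt{h^2+s_i(u)^2}},\qquad\theta_i=\frac{w_i-u}{\sqrt{h^2+s_i(u)^2}}.$$

*Proof.* Let $(X,r)$ be centered and jointly Gaussian, with $\mathrm{Cov}(X,r)=b$ and $\mathrm{Var}\,r=s^2>0$. Then $X-br/s^2$ is independent of $r$. The weight $e^{-r^2/2h^2}$ has mean $h/\sqrt{h^2+s^2}$, and it turns $r$ into a centered Gaussian of variance $s^2h^2/(h^2+s^2)$. Thus $X$ stays centered Gaussian, and its covariance decreases by $bb^\top/(h^2+s^2)$. The same conclusion is trivial for $s=0$. Apply this to each component, with $b=w_i-u$. ∎

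**Lemma 2.** Let $X\sim N(0,I-\theta\theta^\top)$ and $X'\sim N(0,I)$ be independent, and put $Z=X'+\iota X$. Then, for every real tensor $T$ of order $n$,
$$\mathbb EZ^{\otimes2m}=(2m-1)!!\,\theta^{\otimes2m},\qquad \mathbb E|\langle T,Z^{\otimes n}\rangle|^2\le4^nn!\,|T|^2 .$$

*Proof.* We have $\mathbb EZZ^\top=\theta\theta^\top$ and $\mathbb EZ\bar Z^\top=2I-\theta\theta^\top$. Wick's formula gives the first identity.

It also writes the second expectation as a sum over $(2n-1)!!\le2^nn!$ pairings. In each term, some slots of each copy of $T$ are contracted with $\theta$. The remaining slots are joined across the two copies by a matrix of norm at most $2$. Each term is therefore at most $2^n|T|^2$ in absolute value. ∎

A *chain* is a sequence of isometries
$$V_0=1,\qquad V_m=(V_{m-1}\otimes I_d)B_m,$$
where $B_m$ has at most $k$ columns and they are orthonormal. Let $U_m\subset(\mathbb R^d)^{\otimes m}$ be the range of $V_m$. We store only the matrices $B_m$. The recursion evaluates $V_m^\top z^{\otimes m}$ in polynomial time.

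**Lemma 3 (implicit moments, after [5, 11]).** Given samples of a thin mixture, one can compute a chain $V_0,\dots,V_t$ and numbers $\hat\mu_0,\dots,\hat\mu_t$ in time $\mathrm{poly}(d,k,2^t,1/\eta,1/\beta)$. With probability at least $1-\beta$, for all $i$ and all $m\le t$,
$$q_i\,\mathrm{dist}(\theta_i^{\otimes m},U_m)^2\le\eta,\qquad\Big|\hat\mu_m-\sum_jq_j|\theta_j|^{2m}\Big|\le\eta .$$

*Proof.* Let $\hat\mu_0$ be an empirical mean of $W$, and put $\eta'=\eta/(3kdt)$. Given $V_{m-1}$, set
$$E=V_{m-1}\otimes I_d,\qquad y_i=E^\top\theta_i^{\otimes m},\qquad A=\sum_iq_iy_iy_i^\top .$$
The matrix $A$ has size at most $kd$ and rank at most $k$.

For a sample $(W,X)$ draw $X'\sim N(0,I)$ and put $y=E^\top(X'+\iota X)^{\otimes m}$. By Lemma 2, $W\,\mathrm{Re}(yy^\top)/(2m-1)!!$ has mean $A$. Since $W^2\le W$, each of its entries has second moment at most
$$4^{2m}(2m)!/((2m-1)!!)^2\le32^m.$$
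By Chebyshev's inequality, averaging gives a symmetric $\hat A$ with $\|\hat A-A\|\le\eta'$ within the stated cost.

Let $B_m$ consist of the top $k$ eigenvectors of $\hat A$, or all of them if there are fewer. Put $\hat\mu_m=\mathrm{tr}\hat A$.

By Weyl's inequality the discarded eigenvalues are at most $\eta'$. Hence $x^\top Ax\le2\eta'$ for unit vectors $x$ orthogonal to the columns of $B_m$. It follows that $q_i|(I-B_mB_m^\top)y_i|^2\le2\eta'$.

Write $e_{i,m}=\mathrm{dist}(\theta_i^{\otimes m},U_m)^2$. By Pythagoras,
$$e_{i,m}=|\theta_i|^2e_{i,m-1}+|(I-B_mB_m^\top)y_i|^2,$$
so $q_ie_{i,m}\le2m\eta'\le\eta$. Finally, $|y_i|^2=|\theta_i|^{2m}-|\theta_i|^2e_{i,m-1}$. The error of $\hat\mu_m$ is thus at most $kd\eta'+2km\eta'\le\eta$. ∎

The next lemma uses only the subspace $U_t$. This matters because the $\theta_i$ have different lengths, and long ones dominate the moments.

**Lemma 4 (rounding).** Let $\delta=1/100$ and $t=\lceil6\delta^{-2}\log(16k)\rceil$. Given a chain, one can draw in polynomial time a unit vector $\hat v$ with the following property. For every unit vector $v$ with $\mathrm{dist}(v^{\otimes t},U_t)\le1/8$,
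$$\Pr\big[\min_\pm|\hat v\pm v|\le\delta\big]\ge25^{-t}/(2t).$$

*Proof.* Draw independent $g_1,\dots,g_t\sim N(0,I_d)$. Put $B_m(g)=(I\otimes g^\top)B_m$, and define
$$C_0=I,\qquad C_{s+1}=B_{t-s}(g_{s+1})C_s,\qquad N_s=\|C_s\|_F^2 .$$
For $s<t$ define a positive semidefinite $d\times d$ matrix $S_s$ by $g^\top S_sg=\|B_{t-s}(g)C_s\|_F^2$. Then
$$\mathrm{tr}S_s=N_s,\qquad N_{s+1}=g_{s+1}^\top S_sg_{s+1},\qquad N_0\le k.$$
Output a top eigenvector of $S_s$, for $s$ uniform in $\{0,\dots,t-1\}$.

Fix $v$ and let $a_s=\langle g_s,v\rangle$. With probability at least $25^{-t}$, all $|a_s|\ge2$. Condition on such values of the $a_s$. Rescaling the $g_s$ does not change any eigenvector, so replace $g_s$ by $g_s/a_s$. The $g_s$ remain independent, $\langle g_s,v\rangle=1$, and
$$\mathbb Eg_sg_s^\top\preceq\tfrac14I+\tfrac34vv^\top\preceq I.$$

Call $s$ *good* if $v^\top S_sv>(1-\delta^2/4)N_s$. If $s$ is not good, then
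$$\mathbb E[N_{s+1}\mid g_1,\dots,g_s]\le(1-3\delta^2/16)N_s.$$
Consequently $\mathbb E[N_t\mathbf 1\{\text{no }s\text{ is good}\}]\le ke^{-3\delta^2t/16}\le1/16$.

Write the projection of $v^{\otimes t}$ onto $U_t$ as $V_tc=v^{\otimes t}+e$, with $|c|\le1$ and $|e|\le1/8$. Then
$$C_tc=1+\langle e,g_t\otimes\dots\otimes g_1\rangle,$$
and the last term has second moment at most $1/64$. So $N_t\ge|C_tc|^2\ge1/4$ with probability at least $15/16$. By Markov's inequality, the probability that no $s$ is good is at most $1/16+1/4<1/2$.

If $s$ is good, all eigenvalues of $S_s$ except the largest are at most $\delta^2N_s/4$. Thus its top eigenvector satisfies $\langle v,\hat v\rangle^2\ge1-\delta^2/2$, which gives $\min_\pm|\hat v\pm v|\le\delta$. ∎

**Lemma 5 (one refinement).** There are a constant $c_0$ and a randomized procedure $\mathrm{Guess}(u,h,\rho)$, defined for $0<\rho\le h$, with running time $\mathrm{poly}(d,1/\alpha)\,k^{O(\log(2h/\rho))}$. For each heavy $i$ with $s_i(u)\le h$ and $|w_i-u|\le\rho$, its output is within $\rho/50$ of $w_i$ with probability at least $k^{-c_0}$.

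*Proof.* Take $t=O(\log k)$ from Lemma 4. Apply Lemma 3 to the slice $(u,h)$, with
$$\beta=\frac12,\qquad\eta=\frac{\alpha}{128}\Big(\frac{\rho}{200h}\Big)^{2t}.$$
Draw $\hat v$ by Lemma 4, draw $j$ uniformly from $\{-100,\dots,100\}$, and output $u+(j\rho/100)\hat v$.

Let $b=w_i-u$. If $|b|\le\rho/100$, then $j=0$ succeeds. Otherwise Lemma 1 gives $q_i\ge\alpha/2$ and $|\theta_i|\ge\rho/(200h)$. When Lemma 3 succeeds, $v=b/|b|$ therefore satisfies the hypothesis of Lemma 4. If $\hat v$ is within $\delta$ of $\pm v$, some $j$ gives error at most $\rho/100+\delta\rho=\rho/50$. ∎

## 3. Descending through the scales

A *state* is a pair $(\mathcal L,h)$, where $\mathcal L$ is a set of at most $k$ points and $h\ge0$. It *covers* $i$ if $s_i(u)\le h$ for some $u\in\mathcal L$.

### 3.1 Halving

**Lemma 6.** From a state $(\mathcal L,h)$ with $h>0$, one can compute a state $(\mathcal L',h/2)$ in time $\mathrm{poly}(d,k,1/\alpha,1/\beta)$. With probability at least $1-\beta$, it covers every heavy $i$ that was covered before and has $\sigma_i\le h/20$.

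*Proof.* Put $g=h/10$. For each $u\in\mathcal L$, run $\mathrm{Guess}(u,h,h)$ a total of $\lceil k^{c_0}\log(2k/\beta)\rceil$ times. With probability at least $1-\beta/2$, each component $i$ in question gets a candidate $u'$ with $s_i(u')\le h/50+h/20\le g$.

We prune the candidates with a Fourier test, in the spirit of [2]. For $\omega=\sqrt{2\log(1/\alpha)}/g$,
$$\mathbb E\cos(\omega r_{u'})=\sum_jp_j\,\alpha^{s_j(u')^2/g^2}.$$
This is at least $\alpha^2$ if some heavy $i$ has $s_i(u')\le g$. It is at most $\alpha^4\le\alpha^2/16$ if all $s_j(u')>2g$.

Estimate it within $\alpha^2/4$ for all candidates, with total failure probability $\beta/2$. Keep those whose estimate is at least $\alpha^2/2$. Let $\mathcal L'$ be a maximal set of survivors with pairwise distances greater than $4g$.

Every survivor is within $2g$ of some $w_j$, so $|\mathcal L'|\le k$. By maximality, each $i$ in question has $s_i(u)\le5g=h/2$ for some $u\in\mathcal L'$. ∎

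### 3.2 Jumping

Halving alone takes a number of rounds that depends on the parameters, and it never reaches $h=0$. The following step removes both defects. Fix an integer $n\ge Cd$, with $C$ a large constant.

**Jump$(\mathcal L,h)$.**

1. For each $u\in\mathcal L$, draw $n^3$ samples. If at least $d$ satisfy $|r_u|\le h$, solve $\langle u',X\rangle=Y$ on the first $d$ of them and put $u'$ in $\mathcal L'$.
2. Draw $n$ new samples, and keep those with $|r_u|\le h$ for some $u\in\mathcal L$. Set
$$h'=n^2\max_{\text{kept samples}}\ \min_{u'\in\mathcal L'}|r_{u'}|,$$
where $\max\emptyset=0$ and $\min\emptyset=\infty$.
3. Return $(\mathcal L',h')$ if $h'<h$, and $(\mathcal L,h)$ otherwise.

The linear systems are almost surely nonsingular. Call the numbers $0$, $\sigma_i$ and $|w_i-w_j|$ the *critical scales*. At most $k^2$ of them are positive.

**Lemma 7.** Let $h>0$, and let $\kappa$ be the largest critical scale not exceeding $2n^3h$. Except with probability $O(kd/n)+ke^{-\alpha n/2}$, the following hold.

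(a) Every covered heavy component remains covered.

(b) The returned scale is at most $n^8\kappa$.

*Proof.* We repeatedly use $\Pr[|N(0,1)|\le x]\le x$.

(a) Let $i$ be heavy and covered. A sample in step 2 comes from $i$ and is kept with probability at least $\alpha/2$. So there is such a sample, except with probability $e^{-\alpha n/2}$.

Except with probability $k/n$, every sample in step 2 satisfies $|r_{u'}|\ge s_j(u')/n^2$ for all $u'\in\mathcal L'$, where $j$ is its component. Applying this to the kept sample from $i$ gives $\min_{u'\in\mathcal L'}s_i(u')\le h'$.

(b) Call $u\in\mathcal L$ *populated* if $\Pr[|r_u|\le h]\ge n^{-2}$. Except with probability $k/n$, no sample in step 2 has $|r_u|\le h$ for an unpopulated $u$.

Fix a populated $u$ and let $I_u=\{i:s_i(u)\le n^3h\}$. For $i,j\in I_u$, the critical scales $\sigma_i$ and $|w_i-w_j|$ are at most $2n^3h$. They are therefore at most $\kappa$.

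Call a sample *bad* if $|X|+|\xi|>n$, or if $|r_u|\le h$ and its component is outside $I_u$. Each of these events has probability at most $n^{-3}$.

By Chebyshev's inequality, step 1 finds $d$ samples except with probability $4/n$. Extend the sample sequence indefinitely for the analysis. Its first $d$ members $(X_l,Y_l)$ with $|r_u|\le h$ are independent, and their law has density at most $n^2$ relative to the original law. Hence, except with probability $3d/n$:

* none of them is bad;
* each $X_l$ is at distance at least $n^{-3}$ from the span of the others.

The matrix with rows $X_l$ then has an inverse of norm at most $\sqrt d\,n^3$. For $i\in I_u$ we also have $|Y_l-\langle w_i,X_l\rangle|\le n\kappa$ for every $l$. Therefore
$$|u'-w_i|\le dn^4\kappa\le n^5\kappa .$$

Except with probability $2/n^2$, no sample in step 2 is bad. Every such sample with $|r_u|\le h$ then comes from some $i\in I_u$, and satisfies
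$$|r_{u'}|\le|w_i-u'||X|+\sigma_i|\xi|\le n^6\kappa.$$
A union bound over $u$ gives $h'\le n^8\kappa$. The returned scale is $\min(h,h')$. ∎

### 3.3 Proof of Theorem 2

Take $n=\lceil(dk/\alpha)^C\rceil$, with $C$ a large constant. Start from $\mathcal L=\{0\}$ and $h=n^2\max|Y|$, the maximum being over $n$ samples. As in Lemma 7(a), this state covers all heavy components, except with probability $1/n+ke^{-\alpha n}$.

A *round* consists of Lemma 6 with $\beta=1/n$, followed by Jump. Record the initial state and the state after each round. Stop when $h=0$, or after $1+k^2m$ rounds, where $m=\lceil\log_2(4n^{11})\rceil$. With probability at least $0.99$, every step succeeds. Assume this.

*The process reaches $h=0$.* Let $\kappa_j$ be the value of $\kappa$ at the jump of round $j$. This sequence is nonincreasing, and after round $j$ we have $h\le n^8\kappa_j$. If $\kappa_j=0$, the process stops. Otherwise $m$ further halvings give $2n^3h<\kappa_j$, so $\kappa$ strictly decreases. There are at most $k^2$ positive critical scales, which proves the claim.

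*Each heavy component is recorded at its own noise level.* Fix a heavy $i$, and consider the first recorded state with $h\le20\sigma_i$. By Lemmas 6 and 7(a), every recorded state up to and including this one covers $i$. So this state contains a point $u$ with
$$\sigma_i\le s_i(u)\le h\le20\sigma_i .$$
If $\sigma_i=0$, then $h=0$ and $u=w_i$. We output all recorded pairs $(u,0)$.

*Going below the noise level.* For each recorded pair $(u,h)$ with $h>0$, let $R=\lceil\log_{50}(20/\gamma)\rceil$ and compute
$$u_0=u,\qquad u_{j+1}=\mathrm{Guess}(u_j,\,2h,\,50^{-j}h)\quad(0\le j<R).$$
For the pair found above, $|u_j-w_i|\le50^{-j}h$ implies $s_i(u_j)\le2h$. So Lemma 5 applies at each step. With probability at least $k^{-c_0R}$ we get $|u_R-w_i|\le50^{-R}h\le\gamma\sigma_i$.

Repeat this $\lceil k^{c_0R}\log(100k)\rceil$ times and output all pairs $(u_R,h)$. With probability at least $0.99$, every heavy component is served. There are $O(k^3\log n)$ recorded pairs, which gives the bounds on size and time.

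For exact recovery, draw $O(\alpha^{-1}\log k)$ fresh samples. Keep the listed points $u$ for which some sample has $r_u=0$. Almost surely only true regressors are kept, and with probability at least $0.99$ all of them are. ∎

### 3.4 Proof of Theorem 5

For a unit vector $u$, put $r_u=\langle u,X\rangle$ and $s_i(u)=\sin\angle(u,v_i)$. The sine of the angle is a metric on lines, and $r_u\sim N(0,s_i(u)^2)$ under component $i$. So the pruning in Lemma 6 applies unchanged. It remains to generate a candidate within $h/10$ of each covered heavy $v_i$.

For $h=1$, apply Lemmas 3 and 4 to the thin mixture $(1,X)$, which has $q_i=p_i$ and $\theta_i=v_i$.

For $h\le1/2$, choose signs so that $v_i=c_iu+b_i$ with $c_i\ge0$ and $b_i\perp u$. Then $|b_i|=s_i(u)$. Under component $i$, the vector $X^\perp=X-r_uu$ has covariance $I-b_ib_i^\top$ on $u^\perp$, and $\mathrm{Cov}(X^\perp,r_u)=-c_ib_i$. By the proof of Lemma 1, $(e^{-r_u^2/2h^2},X^\perp)$ is a thin mixture with the same formula for $q_i$ and with
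$$\theta_i=b_i\sqrt{\frac{1+h^2}{h^2+|b_i|^2}} .$$

If $i$ is heavy and $s_i(u)\le h$, the proof of Lemma 5 yields $\hat b\perp u$ with $|\hat b|\le h$ and $|\hat b-b_i|\le h/50$, with probability at least $k^{-c_0}$. The unit vector $\sqrt{1-|\hat b|^2}\,u+\hat b$ is then within $h/25$ of $v_i$. Performing $O(\log(2/\varepsilon))$ halvings proves the theorem. ∎

## 4. Density estimation: proof of Theorem 1

We build a polynomial-size dictionary whose span nearly contains the density, and fit it by least squares. Hermite expansion followed by rejection sampling is used in [5]. The coupling that removes light components also appears in [6].

Assume $\varepsilon\le1/12$. It suffices to achieve error $7\varepsilon$. Put $\alpha=(\varepsilon/(dk))^C$, for a large constant $C$.

### Step 1: a reference law

Apply Theorem 2 with $\gamma=1/8$. Replace each pair $(u,h)$ by the pairs $(u,lh/1000)$ for $1\le l\le1000$, and remove duplicates. This gives pairs $(u_j,\tau_j)$ for $j\le J$, where
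$$J\le k^{O(1)}\log(d/\alpha).$$
Every heavy $i$ has an index $j=j(i)$ with
$$|w_i-u_j|\le\tau_j/8,\qquad\sigma_i\le\tau_j\le1.02\,\sigma_i .\tag{1}$$

Let $Q_j=P_{u_j,\tau_j}$, $Q=J^{-1}\sum_jQ_j$ and $\pi_j=dQ_j/dQ$. These ratios can be evaluated. If $\tau_j=0$, then almost surely $\pi_j$ equals $J$ on the hyperplane $r_{u_j}=0$ and vanishes off it. The other $\pi_j$ vanish on these hyperplanes, and elsewhere they are explicit ratios of Gaussian densities. Since $\pi_j\le J$,
$$\|\pi_jf\|_{L^p(Q)}\le J\|f\|_{L^p(Q_j)}\qquad(p\ge1).\tag{2}$$

Let $P^\circ=\sum_i p_i^\circ P_{w_i,\sigma_i}$ be $P$ conditioned on the component being heavy. Then $d_{TV}(P,P^\circ)\le k\alpha$. With $\ell_i=dP_{w_i,\sigma_i}/dQ_{j(i)}$, its density is
$$g^\circ=\frac{dP^\circ}{dQ}=\sum_{i\text{ heavy}}p_i^\circ\,\pi_{j(i)}\,\ell_i .$$
For a noiseless component, $\ell_i=1$.

### Step 2: expanding one component

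Fix a heavy $i$ with $\sigma_i>0$, and write $(u,\tau)=(u_{j(i)},\tau_{j(i)})$. Write $w_i-u=\nu\tau v$, with $|v|=1$ and $\nu\ge0$. Put $\chi=s_i(u)^2/\tau^2-1$. By (1), $\nu\le1/8$ and $|\chi|\le1/8$.

The ratio $\ell_i$ depends only on $(\langle v,X\rangle,r_u/\tau)$. This pair has law $N(0,I_2)$ under $Q_{j(i)}$, and law $N(0,I_2+E)$ under component $i$, where
$$E=\begin{pmatrix}0&\nu\\\nu&\chi\end{pmatrix},\qquad\|E\|\le\frac14 .$$
Expand in the orthonormal Hermite polynomials $\psi_m$:
$$\ell_i=\sum_{m,a\ge0}c_{m,a}\,\psi_m(\langle v,X\rangle)\,\psi_a(r_u/\tau).$$
The Hermite generating function and Parseval's identity give
$$\sum_{m,a}c_{m,a}\frac{x^my^a}{\sqrt{m!\,a!}}=e^{\nu xy+\chi y^2/2},\qquad\sum_{m,a}c_{m,a}^2=\det(I-E^2)^{-1/2}.$$
Both identities hold whenever $\|E\|<1$. Doubling $E$ multiplies $c_{m,a}$ by $2^{(m+a)/2}$, so
$$\sum_{m,a}2^{m+a}c_{m,a}^2=\det(I-4E^2)^{-1/2}\le\frac43 .\tag{3}$$
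In particular, (2) gives $\|g^\circ\|_{L^2(Q)}\le2J$.

The coefficient $c_{m,a}$ is $\nu^m$ times a function of $\chi$. Applying (3) at $\nu=1/8$ shows that $|c_{m,a}|\le2(8\nu)^m$. In the slice $(u,\tau)$ we have $|\theta_i|=\nu/\sqrt{2+\chi}\ge2\nu/3$ and $q_i\ge\alpha/2$. Hence
$$|c_{m,a}|\le2\,(12|\theta_i|)^m .\tag{4}$$

### Step 3: the dictionary

For a tensor $T$ of order $m$ define
$$H_T(x)=\mathbb E_{G\sim N(0,I)}\,\mathrm{Re}\langle T,(x+\iota G)^{\otimes m}\rangle/\sqrt{m!}\,.$$
This is linear in $T$, and $H_{v^{\otimes m}}(x)=\psi_m(\langle v,x\rangle)$ for unit $v$. Lemma 2 with $\theta=0$ gives $\|H_T\|_2\le2^m|T|$ under the standard Gaussian law.

Let $\tilde H_T$ be the same expression with the expectation replaced by an average over $n_0$ stored draws of $G$. For $|T|=1$, Lemma 2 also gives $\mathbb E\|\tilde H_T-H_T\|_2^2\le4^m/n_0$.

Set
$$M=\lceil2\log_2(J/\varepsilon)\rceil,\qquad\zeta=\frac{\varepsilon}{J(M+1)^2(2\cdot24^M+2\sqrt k)} .$$
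For each $j$ with $\tau_j>0$, apply Lemma 3 to the slice $(u_j,\tau_j)$, with $t=M$, $\eta=\alpha\zeta^2/2$ and $\beta=1/(100J)$. Call the resulting isometries $V_{j,m}$ and their ranges $U_{j,m}$.

The dictionary consists of the functions $\pi_j$ for $\tau_j=0$, and the functions
$$\pi_j\cdot\tilde H_T(X)\,\psi_a(r_{u_j}/\tau_j)\qquad(\tau_j>0,\ \ m+a\le M,\ \ T\text{ a column of }V_{j,m}).$$
List them as $f=(f_1,\dots,f_D)$, where $D\le Jk(M+1)^2$. Take $n_0=\lceil100D4^M/\zeta^2\rceil$. By Markov's inequality, all these columns satisfy $\|\tilde H_T-H_T\|_2\le\zeta$ with probability at least $0.99$. Each $f_l$ can be evaluated in polynomial time.

For $\sigma_i>0$ and $j=j(i)$, we approximate $\ell_i$ in $L^2(Q_j)$ in three stages.

1. Drop the terms with $m+a>M$. By (3), the error is at most $2^{-M/2}\le\varepsilon/J$.
2. In each remaining term, project $c_{m,a}v^{\otimes m}$ onto $U_{j,m}$. We have $\mathrm{dist}(\theta_i^{\otimes m},U_{j,m})\le\zeta$. By (4), the term changes by at most $2\cdot24^M\zeta$.
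3. Expand the projection in the columns of $V_{j,m}$, and replace $H$ by $\tilde H$. Each term changes by at most $2\sqrt k\,\zeta$.

The total error is at most $2\varepsilon/J$. By (3), the coefficient vector has norm at most $2$. Averaging over the heavy $i$ and using (2), we obtain $c^*\in\mathbb R^D$ with
$$|c^*|\le2,\qquad\|\langle c^*,f\rangle-g^\circ\|_{L^2(Q)}\le2\varepsilon .\tag{5}$$

### Step 4: fitting

Let $\Gamma=\mathbb E_Q[ff^\top]$ and $b=\mathbb E_{P^\circ}f$. Gaussian hypercontractivity states that $\|p\|_4\le3^{M/2}\|p\|_2$ for polynomials $p$ of degree at most $M$. Together with (2), it gives
$$\|f_l\|_{L^4(Q)}\le F:=J\,3^{M/2}(2^M+1).$$
By Cauchy–Schwarz, $\mathbb E_Q(f_lf_{l'})^2\le F^4$ and $\mathbb E_{P^\circ}f_l^2\le2JF^2$. Therefore $n_1=\mathrm{poly}(k,J,1/\varepsilon)$ samples from each of $Q$ and $P^\circ$ give empirical averages with
$$\|\hat\Gamma-\Gamma\|\le\varepsilon^2,\qquad|\hat b-b|\le\varepsilon^2,$$
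with probability at least $0.99$.

We can simulate $Q$. In place of $P^\circ$ we use samples from $P$, which adds at most $n_1k\alpha$ to the failure probability. The bound on $n_1$ is only polylogarithmic in $1/\alpha$. So $n_1k\alpha\le0.01$ and $k\alpha\le\varepsilon$ when $C$ is large enough.

Let $\hat c=(\hat\Gamma+2\varepsilon^2I)^{-1}\hat b$. It minimizes $\hat{\mathcal R}(c)=c^\top\hat\Gamma c-2\langle c,\hat b\rangle+2\varepsilon^2|c|^2$. Put
$$\mathcal R(c)=c^\top\Gamma c-2\langle c,b\rangle=\|\langle c,f\rangle-g^\circ\|_{L^2(Q)}^2-\|g^\circ\|_{L^2(Q)}^2.$$
For all $c$,
$$\mathcal R(c)-\varepsilon^2\le\hat{\mathcal R}(c)\le\mathcal R(c)+4\varepsilon^2|c|^2+\varepsilon^2 .$$
Thus $\mathcal R(\hat c)\le\mathcal R(c^*)+18\varepsilon^2$, and (5) gives $\|\langle\hat c,f\rangle-g^\circ\|_{L^2(Q)}\le5\varepsilon$.

Let $\hat g$ be $\langle\hat c,f\rangle$ clipped to $[0,K]$, where $K=4J^2/\varepsilon$. Since $\mathbb E_Q(g^\circ-K)_+\le4J^2/K=\varepsilon$, we have $\|\hat g-g^\circ\|_{L^1(Q)}\le6\varepsilon$.

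Let $\hat P$ be the probability law proportional to $\hat g\,Q$. Then $d_{TV}(\hat P,P^\circ)\le6\varepsilon$, so $d_{TV}(\hat P,P)\le7\varepsilon$. To sample from $\hat P$, draw from $Q$ and accept with probability $\hat g/K$. The acceptance rate is at least $1/(2K)$. The failure probabilities above sum to less than $0.1$. ∎

## 5. Parameters below the noise level: proof of Theorem 3

Divide $Y$ by $\sigma+\Delta$. We may then assume that $\Delta=1/\lambda$ and all $\sigma_i\le1$. Note that $k\le1/\alpha$.

The Fourier test of Lemma 6 sees only the sums $|w_i-u|^2+\sigma_i^2$. The thinness of a slice lets us separate the two terms. Put $a_i=1/(1+\sigma_i^2)\in[1/2,1]$. In the slice $(u,1)$, Lemma 1 gives
$$z_i:=1-|\theta_i|^2=\frac1{1+a_i|w_i-u|^2},\qquad q_i=p_i\sqrt{a_iz_i}.$$
Define
$$F_L(u)=\sum_iq_iz_i^L .$$
For large $L$, this function has a narrow peak at each regressor, whatever its noise level.

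**Lemma 8.** One can estimate $F_L(u)$ within $\zeta$, with failure probability $\beta$, in time
$$\mathrm{poly}(d,k,1/\zeta,1/\beta)\,\exp\!\big(O(\sqrt{L\log(4/\zeta)})\big).$$

*Proof.* We use the approximation of monomials of Newman and Rivlin [12], in the form given in [14]. Let $S$ be a sum of $L$ independent uniform signs, and let $T_m$ denote the Chebyshev polynomials. Since $\mathbb E\cos(S\phi)=\cos^L\phi$, we have $z^L=\mathbb E\,T_{|S|}(z)$ on $[-1,1]$.

Put $t=\lceil\sqrt{2L\log(4/\zeta)}\rceil$. By Hoeffding's inequality, the polynomial
$$A(x)=\mathbb E\big[T_{|S|}(1-x)\mathbf 1\{|S|\le t\}\big]$$
is within $\zeta/2$ of $(1-x)^L$ on $[0,1]$. The recurrence $T_{m+1}(z)=2zT_m(z)-T_{m-1}(z)$ shows that the absolute values of the coefficients of $T_m(1-x)$ sum to at most $5^m$.

Hence $\sum_iq_iA(|\theta_i|^2)$ is within $\zeta/2$ of $F_L(u)$. It is a known linear combination of the numbers $\sum_iq_i|\theta_i|^{2m}$, $m\le t$, with total coefficient size at most $5^t$. Apply Lemma 3 with $\eta=5^{-t}\zeta/2$. ∎

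For $0<x\le1$, the inequalities $y/(1+y)\le\log(1+y)\le y$ give
$$\begin{aligned}|w_i-u|\le x\Delta&\ \Longrightarrow\ q_iz_i^L\ge(\alpha/2)\,e^{-x^2L\Delta^2},\\|w_i-u|\ge x\Delta&\ \Longrightarrow\ q_iz_i^L\le p_i\,e^{-x^2L\Delta^2/3}.\end{aligned}\tag{6}$$

For a large constant $C$, set
$$L=\lceil C\lambda^2\log(\lambda/(\alpha\varepsilon))\rceil,\qquad N=L\Delta^2,\qquad\vartheta=e^{-N/6}/\alpha .$$
We estimate all values of $F_L$ and $F_{L+1}$ within $e^{-N}$. Each estimate costs $\mathrm{poly}(d,k,1/\beta)\,e^{O(\lambda N)}$. Take $\beta$ to be $1/100$ divided by the number of calls made below. The total time is then as claimed.

**Selecting one point per component.** Theorem 2 with $\gamma=\Delta/100$ gives $k^{O(\log(2\lambda))}\log(d/\alpha)$ candidates, including one within $\Delta/100$ of each $w_i$. By (6), such a candidate has $F_L\ge(\alpha/2)e^{-N/10^4}$. A candidate farther than $\Delta/10$ from every regressor has $F_L\le e^{-N/300}$.

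Keep the candidates whose estimate is at least $e^{-N/1000}$. For large $C$, this retains all candidates of the first kind and none of the second. A maximal $\Delta/2$-separated set of survivors therefore consists of exactly one point within $\Delta/10$ of each $w_i$.

**Reading off the parameters.** Let $u$ be the point selected for $w_i$, and let $|u'-u|\le\rho:=\Delta/10$. Then $u'$ is within $\Delta/5$ of $w_i$, and at distance at least $4\Delta/5$ from every other regressor.

For $L'\in\{L,L+1\}$, (6) shows that the $i$-th term of $F_{L'}(u')$ is at least $(\alpha/2)e^{-(N+1)/25}$. The other terms sum to at most $e^{-16N/75}$. So the estimate $\hat F_{L'}(u')$ equals the $i$-th term times $1+O(\vartheta)$. It follows that
$$\frac{\hat F_L(u')}{\hat F_{L+1}(u')}=\varphi(u')+O(\vartheta),\qquad\varphi(u'):=1+a_i|w_i-u'|^2 .$$
The function $\varphi$ is quadratic. For any unit vector $e$,
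$$\varphi(u+\rho e)+\varphi(u-\rho e)-2\varphi(u)=2a_i\rho^2,$$
$$\varphi(u-\rho e)-\varphi(u+\rho e)=4a_i\rho\,\langle w_i-u,e\rangle .$$
We thus obtain $a_i$, $\sigma_i^2$ and $\langle w_i-u,e\rangle$, each within $O(\lambda^2\vartheta)$.

Apply Lemma 3 to the slice $(u,1)$, with $t=1$ and $\eta=\alpha\vartheta^2$. It gives a subspace $U_1$ of dimension at most $k$ with $\mathrm{dist}(w_i-u,U_1)=O(\vartheta)$. Letting $e$ run over an orthonormal basis of $U_1$, we recover $w_i$ within $O(\sqrt k\,\lambda^2\vartheta)$.

Finally, at the point $u$,
$$p_i=(q_iz_i^L)\,\varphi(u)^{L+1/2}\,a_i^{-1/2}.$$
Substituting our estimates gives $p_i$ with relative error $O(L\vartheta)$. For large $C$, all these errors are at most $\varepsilon\Delta^2$. Undoing the scaling proves the theorem. ∎

## 6. The lower bound: proof of Theorem 4

We match moments on a packing, as Regev and Vijayaraghavan [13] did for Gaussian location mixtures. Scale so that $\sigma=1$ and $\Delta=1/\Lambda$. Put
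$$D=\Big\lceil\frac{\log(k+1)}{\log(\Lambda/2)}\Big\rceil\le d,\qquad n=\Big\lfloor\frac{\Lambda D}{100}\Big\rfloor .$$
The upper bound on $\Lambda$ gives $D\ge\log k/\log\Lambda\ge4\log\Lambda$, so $2^D\ge\Lambda$. Therefore
$$(\Lambda/4)^D\le(\Lambda/2)^{D-1}<k+1\le(\Lambda/2)^D .$$

**Two mixtures with matching moments.** By volume comparison, a maximal $\Delta$-separated subset of the ball of radius $1/2$ in $\mathbb R^D\subset\mathbb R^d$ has at least $(\Lambda/2)^D$ points. Choose $k+1$ of them, $w_0,\dots,w_k$, and split them into two nearly equal halves.

Polynomials of degree at most $n$ on $\mathbb R^D$ form a space of dimension
$$\binom{n+D}{D}\le\big(e(1+\Lambda/100)\big)^D\le(\Lambda/16)^D\le\frac{k+1}4 .$$
This is less than the size of either half. So there is a nonzero vector $c$, supported on the first half, with $\sum_jc_jf(w_j)=0$ for every such polynomial $f$. In particular $\sum_jc_j=0$. Normalize it so that $c_a=1=\max_j|c_j|$ for some index $a$. Choose $c'$ and an index $b$ in the second half in the same way.

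Let $y_j=2$ for $j\notin\{a,b\}$, and $y_a=y_b=0$. Define
$$p=\frac{y+c}{2(k-1)},\qquad p'=\frac{y+c'}{2(k-1)} .$$
These are probability vectors with exactly $k$ positive entries, each at least $1/(2k)$. Let $P$ and $P'$ be the corresponding $k$-MLRs with noise level $1$. The point $w_a$ is a regressor of $P$, and it is at distance at least $\Delta$ from every regressor of $P'$. So an estimator with error below $\Delta/2$ distinguishes $P$ from $P'$.

**The mixtures are close.** In terms of the monic Hermite polynomials,
$$\frac{dP_{w,1}}{dP_{0,1}}=e^{Y\langle w,X\rangle-\langle w,X\rangle^2/2}=\sum_{m\ge0}\frac{\mathrm{He}_m(Y)\,\langle w,X\rangle^m}{m!}.$$
The terms are orthogonal in $L^2(P_{0,1})$. For $|w|\le1/2$, the $m$-th term has squared norm $|w|^{2m}(2m-1)!!/m!\le2^{-m}$.

In $P-P'$, all terms with $m\le n$ cancel. Since $\sum_j|p_j-p_j'|\le2$ and $n\ge\Lambda\log k/(200\log\Lambda)$,
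$$d_{TV}(P,P')\le2^{-n/2}\le k^{-\Lambda/(600\log\Lambda)} .$$
A test that is correct with probability $2/3$ under both laws needs at least $1/(3\,d_{TV}(P,P'))$ samples. ∎

## References

1. B. Barak, J. Kelner, D. Steurer. Dictionary learning and tensor decomposition via the sum-of-squares method. STOC 2015.
2. S. Chen, J. Li, Z. Song. Learning mixtures of linear regressions in subexponential time via Fourier moments. STOC 2020. arXiv:1912.07629.
3. I. Diakonikolas, J. Diakonikolas, P. Wang, N. Zarifis. Learning positive linear combinations of ReLUs in fully polynomial time. arXiv:2610.32940.
4. I. Diakonikolas, D. Kane. Small covers for near-zero sets of polynomials and learning latent variable models. FOCS 2020. arXiv:2012.07774.
5. I. Diakonikolas, D. Kane. Implicit high-order moment tensor estimation and learning latent variable models. arXiv:2411.15669.
6. T. N. Do, H. Q. Dao. Optimal recovery from moments and polynomial-time density estimation for Gaussian location mixtures. arXiv:2611.36890.
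7. Y. Huang, L. Chen. On the robust learning mixtures of linear regressions. arXiv:2305.15317.
8. J. Kwon, C. Caramanis. EM converges for a mixture of many linear regressions. arXiv:1905.12106.
9. A. Lanteri, M. Maggioni, S. Vigogna. Conditional regression for single-index models. arXiv:2002.10008.
10. Y. Li, Y. Liang. Learning mixtures of linear regressions with nearly optimal complexity. COLT 2018.
11. A. Liu, J. Li. Clustering mixtures with almost optimal separation in polynomial time. STOC 2022.
12. D. J. Newman, T. J. Rivlin. Approximation of monomials by lower degree polynomials. Aequationes Mathematicae 14, 1976.
13. O. Regev, A. Vijayaraghavan. On learning mixtures of well-separated Gaussians. FOCS 2017.
14. S. Sachdeva, N. Vishnoi. Faster algorithms via approximation theory. Foundations and Trends in Theoretical Computer Science 9, 2014.
15. X. Yi, C. Caramanis, S. Sanghavi. Solving a mixture of many random linear equations by tensor decomposition and alternating minimization. Preprint, 2016.
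16. Z. Zheng. Polynomial learning of positive ReLU networks under Gaussian inputs. arXiv:2610.25116.
17. F. Zhou. Linear regression with self-selection bias in polynomial time. arXiv:2611.17228.
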